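# Elementary equivalence of right-angled Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify right-angled Artin groups up to elementary equivalence, in terms of the cores of their defining graphs, and deduce an obstruction to their homogeneity. The proof does not use the solution of Tarski's problem, which it contains as a special case.

## 1. Introduction

Sela [Se1] and Kharlampovich–Myasnikov [KM] solved Tarski's problem by showing that the natural embeddings between non-abelian free groups are elementary. Sela extended this to towers over torsion-free hyperbolic groups [Se2]. Such theorems are the main way to prove that two tuples have the same type when no automorphism relates them.

A countable group is *homogeneous* if finite tuples with the same type lie in the same automorphism orbit. Dente-Byron and Perin [DP] characterized the homogeneous torsion-free hyperbolic groups, and each of their obstructions rests on Sela's embedding theorem. That theorem is usually treated as a black box (see [GLS]). Here we prove its analogue for right-angled Artin groups, and use it to solve Tarski's problem for this class.

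Let $\Gamma$ be a finite simplicial graph. The group $A_\Gamma$ is generated by the vertices of $\Gamma$, with the relations that adjacent vertices commute. For a set $U$ of vertices, let $U^\perp$ be the set of vertices adjacent to every vertex of $U$, and put $\mathrm{lk}(t)=\{t\}^\perp$. We call $U$ *irreducible* if it is nonempty and is not the join of two nonempty subsets.

**Definition 1.1.** A vertex $t$ is *redundant* if $\mathrm{lk}(t)=W^\perp$ for some irreducible $W\subseteq\Gamma\setminus t$ with $|W|\ge2$. A *core* of $\Gamma$ is a graph obtained by deleting redundant vertices one at a time until none remains.

**Theorem 1.2.** *If $t$ is redundant, then $A_{\Gamma\setminus t}$ is an elementary subgroup of $A_\Gamma$.*

**Theorem 1.3.** *The core of a graph is unique up to isomorphism. Two right-angled Artin groups are elementarily equivalent if and only if their graphs have isomorphic cores.*

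**Theorem 1.4.** *Let $\Gamma_0\subseteq\Gamma$ be a core. If $A_\Gamma$ is homogeneous, then every automorphism of the graph $\Gamma_0$ extends to an automorphism of the graph $\Gamma$.*

**Example 1.5.** In a graph with at least three vertices and no edges, every vertex is redundant. Theorem 1.2 then says that $F_n\prec F_{n+1}$ for $n\ge2$.

**Example 1.6.** In a tree, the redundant vertices are the leaves whose neighbour has valence at least $3$. Two trees with at least three vertices therefore define elementarily equivalent groups exactly when they become isomorphic after all their leaves are removed.

**Example 1.7.** Take the graph product over a pentagon of free groups of ranks $n_1,\dots,n_5\ge2$. All these groups have the same theory. Such a group can be homogeneous only if the five ranks are equal.

Casals-Ruiz, Kazachkov and de la Nuez González [CKN] attached a core to $\Gamma$, proved that it is an invariant of the theory of $A_\Gamma$, and conjectured that it is a complete invariant. Theorem 1.3 establishes a classification of this form. Since we use our own definition of the core, we also prove invariance, following their idea of reading the graph from centralizers.

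In the other direction, Sela's work on free products [Se3] and the Feferman–Vaught theorem handle graphs built from points by joins and disjoint unions. When $\mathrm{lk}(t)$ is empty, André and Fruchter [AF] proved that the embedding in Theorem 1.2 preserves $\exists\forall\exists$-formulas. Theorem 1.4 is the counterpart of the third obstruction of [DP], and extends the observation in [AP] that $F_2\times F_3$ is not homogeneous. We do not know whether its converse holds.

Let us describe the proof of Theorem 1.2. Fix a vertex $v$ and an infinite integer $\lambda$. The elements of an ultrapower of $A_\Gamma$ with $O(\lambda)$ letters $v^{\pm1}$ form a group $B$, which acts on a real tree with point stabilizer $K$. A back-and-forth argument shows that types in $B$ are controlled by the way segments overlap their translates. Compactness then moves a witness of a formula into a subgroup assembled from $K$, lines, surfaces and generic segments. Automorphisms of this subgroup shorten the witness. By induction on formulas, the subgroup and $B$ are both elementary in the ultrapower, and Theorem 1.2 follows quickly.

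Generic words go back to Merzlyakov [Me], and shortening to Rips and Sela [RS]. Subgroups of ultrapowers defined by growth are studied in [EB], where their elementarity is related to linear bounds on witnesses. Such bounds are proved there for positive formulas over torsion-free hyperbolic groups.

## 2. Trees and cones

This section sets up the actions we use and lists the results on real trees that we quote. Throughout, $G=A_\Gamma$ and $n=|\Gamma|$.

### 2.1 The tree of a vertex

A *parabolic* subgroup is a conjugate of some $A_U$. Parabolic subgroups are closed under intersections and under taking roots. If $gA_Ug^{-1}\le A_{U'}$, then $U\subseteq U'$ and $g\in A_{U'}A_{U^\perp}$ (see [AM, Section 3]). Hence the normalizer of $A_U$ is $A_U\times A_{U^\perp}$, nested conjugate parabolic subgroups are equal, and a chain of parabolic subgroups has at most $n+1$ terms.

Fix a vertex $v$. Then $G$ is an HNN extension of $A_{\Gamma\setminus v}$ over $A_{\mathrm{lk}(v)}$ with stable letter $v$. Let $T$ be its Bass–Serre tree, with base vertex $o$ and base edge $e_0=[o,vo]$. Put $\ell(g)=d(o,go)$, and write $\tau$ for translation length. Stabilizers of paths and arcs are always pointwise.

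We call $W$ *closed* if $W=W^{\perp\perp}$, and *admissible* if it is irreducible, contains $v$, and has at least two vertices. Put $P_W=A_{W^\perp}$. For closed $W$, the normalizer of $P_W$ is $P_W\times A_W$.

**Lemma 2.1.**

(a) *Every path of positive length in $T$ is a translate of a path $[o,uo]$ with $u\in A_W$ and stabilizer $P_W$, for some closed irreducible $W\ni v$.*

(b) *No element reverses a path of positive length.*

(c) *If the axes of loxodromic elements $g,h$ share a path of length at least $(n+2)(\tau(g)+\tau(h))$, they coincide. The setwise stabilizer of an axis is the direct product of its pointwise stabilizer and an infinite cyclic group of translations.*

*Proof.* (a) Translate the path so that its stabilizer is $A_U$. If $A_U$ fixes $ge_0$, then $U\subseteq\mathrm{lk}(v)$ and $g\in A_{U^\perp}A_{\mathrm{lk}(v)}$. Let $W$ be the irreducible join factor of $U^\perp$ containing $v$. The other factors commute with $A_W$ and fix $e_0$. So the edges of the path lie in $A_We_0$ and are fixed by $P_W$. This gives $W^\perp=U$. The other factors lie in $W^\perp\cap U^\perp=\emptyset$, so $W=U^\perp$. Finally, translate by an element of $A_W$.

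(b) The square of such an element would fix the path, whose stabilizer is closed under roots.

(c) Let $x$ be a vertex on the axis of $g$, and let $P_j$ be the stabilizer of $[x,g^jx]$. Then $P_{j+1}=P_j\cap gP_jg^{-1}$, and $P_j=P_{j+1}$ for some $j\le n+1$. This $P_j$ is normalized by $g$, so it fixes the whole axis. It follows that both axes have the same pointwise stabilizer $P$, and that $P$ contains the commutator of $g$ and $h$. Thus $h$ preserves the axis of $g$. The last assertion follows from (a), (b) and the description of the normalizer of $P_W$. ∎

### 2.2 The cone

A set is *small* if its cardinality is at most $2^{\aleph_0}$. We fix a nonstandard extension, denoted by $*$, in which every small, finitely satisfiable family of internal conditions has a solution. For an infinite integer $\lambda$, put
$$B=B_\lambda=\{g\in G^*:\ell(g)/\lambda\text{ is finite}\},\qquad |g|=\mathrm{st}(\ell(g)/\lambda),\qquad K=\{g\in B:|g|=0\}.$$
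Note that $G\le K$.

Take the points of $T^*$ at distance $O(\lambda)$ from $o$, divide distances by $\lambda$, and identify points at infinitesimal distance. This gives a real tree $X$. The group $B$ acts transitively on $X$, and $K$ is the stabilizer of $o$. The image in $X$ of an internal path or line is its *trace*. Arcs are compact and nondegenerate, and two subtrees *overlap* if they share an arc.

A *periodic line* is the trace of the axis of a loxodromic $c\in G^*$ with $\tau(c)/\lambda$ infinitesimal. By Lemma 2.1(c), overlapping periodic lines come from the same axis. An arc is *periodic* if it lies in a periodic line.

**Lemma 2.2.**

(a) *No element of $B$ exchanges the endpoints of an arc.*

(b) *The stabilizer of a non-periodic arc $I$ is the stabilizer of an internal path with trace $I$. Hence, for some closed admissible $W$, the arc $I$ is a translate of an arc $[o,uo]$ with $u\in A_W^*$ and stabilizer $P_W^*$.*

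(c) *If $I$ is non-periodic, there is $\delta>0$ such that any element moving both endpoints of $I$ by at most $\delta$ fixes $I$.*

*Proof.* Part (a) follows from Lemma 2.1(b).

An element fixing $I$ cannot be loxodromic on $T^*$, since $I$ would then be periodic. So it fixes an internal path with trace $I$. These paths are closed under finite intersections and have parabolic stabilizers, so one of the stabilizers contains all the others. Now apply Lemma 2.1(a). We have $W\ne\{v\}$ because the axis of $v$ has periodic trace. This proves (b).

For (c), suppose that $g_j$ moves the endpoints by at most $1/j$ and does not fix $I$. If infinitely many $g_j$ are loxodromic on $T^*$, almost all of these have the same axis. Its trace contains $I$, and its minimal translation length is $o(\lambda)$, a contradiction.

We may therefore assume that $g_j$ is elliptic. It then fixes the arc $I_j$ obtained by removing length $1/j$ from each end of $I$. For large $j$ the arc $I_j$ is non-periodic. The stabilizers of these arcs form a decreasing sequence of parabolic subgroups, so they eventually equal the stabilizer of $I$. This is again a contradiction. ∎

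### 2.3 Convex subgroups

**Definition 2.3.** A subgroup $K\le H\le B$ is *convex* if $X_H=Ho$ is a subtree. An *$H$-arc* is an arc contained in a translate of $X_H$.

We have $g\in H$ if and only if $go\in X_H$. In particular, **translates of $X_H$ are equal or disjoint**. So if $[o,go]$ is a finite union of $H$-arcs, then $g\in H$.

For a family $\mathcal Y$ of subtrees, let $H(\mathcal Y)$ consist of $K$ and all $g$ such that $[o,go]$ is a finite union of translates of arcs contained in members of $\mathcal Y$. This is a convex subgroup. We call it *small* if $\mathcal Y$ can be taken to be a small family of arcs. Every small subset of $B$ lies in a small convex subgroup, and convex subgroups generate a convex subgroup.

A *$K$-morphism* is a homomorphism from a convex subgroup to $B$ which is the identity on $K$. It is *short* if it does not increase $|\cdot|$, and *isometric* if it preserves $|\cdot|$. It then induces an equivariant map of trees which is $1$-Lipschitz, respectively isometric. An isometric $K$-morphism is injective and has convex image.

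**Lemma 2.4.** *Let $1\in\Sigma=\Sigma^{-1}\subseteq B$. Assume that for all $s\in\Sigma$ and $p\in[o,so]$ there is $r\in\Sigma$ with $ro=p$ and $r^{-1}s\in\Sigma$. Let $f:\Sigma\to B$ respect inverses, satisfy $f(rs)=f(r)f(s)$ whenever $r,s,rs\in\Sigma$ and $|rs|=|r|+|s|$, and satisfy*
$$ks=s'k'\ \Longrightarrow\ kf(s)=f(s')k'\qquad(s,s'\in\Sigma,\ k,k'\in K).\tag{1}$$
*Then $f$ extends to a $K$-morphism on $\langle K,\Sigma\rangle$. The extension is short if $|f(s)|\le|s|$ on $\Sigma$. It is isometric if $|f(s)|=|s|$ on $\Sigma$ and the converse of (1) holds.*

*Proof.* By (1), $f$ is the identity on $\Sigma\cap K$. Consider a word $k_0s_1k_1\cdots s_mk_m$ with $k_i\in K$ and $s_i\in\Sigma\setminus K$. It *backtracks* at $i$ if $[o,s_i^{-1}o]\cap k_i[o,s_{i+1}o]$ is an arc $[o,p]$.

In that case, apply the hypothesis on $\Sigma$ to $s_i^{-1}$ and $s_{i+1}$ to get $r,r'$ with $ro=p=k_ir'o$. Then $k_ir'=rk'$ for some $k'\in K$. Replace $s_ik_is_{i+1}$ by $(s_ir)k'(r'^{-1}s_{i+1})$, and absorb any letter lying in $K$. This changes neither the value of the word nor its value under $f$. It either decreases $m$, or keeps $m$ and removes one backtrack.

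We thus reach a word without backtracking, whose value has length $\sum|s_i|$. This proves the first two assertions. Under the last hypotheses, a backtrack in the image of such a word gives $k_if(r')=f(r)k'$, for initial parts $r,r'$ of $s_i^{-1},s_{i+1}$ of the same positive length. The converse of (1) then gives a backtrack in the original word. ∎

Taking $\Sigma=H\cup H'$ gives the following.

**Corollary 2.5.** *Let $f,f'$ be isometric $K$-morphisms on $H,H'$ which agree on $H\cap H'$ and satisfy $f(H)\cap f'(H')=f(H\cap H')$. They have a common isometric extension to $\langle H,H'\rangle$.*

### 2.4 Results on real trees

An action is *indecomposable* if, for any arcs $I,J$, finitely many translates of $I$ cover $J$ with consecutive ones overlapping. A *surface action* is the minimal action of the fundamental group of a compact hyperbolic surface dual to an arational measured foliation. It is indecomposable, with dense orbits and trivial arc stabilizers. Its nontrivial point stabilizers are the maximal boundary subgroups. We use the following results.

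**(R1)** [GLP, Theorem 3.1] Take finitely many isometries between closed subintervals of a finite union $D$ of compact intervals. Consider the orbits of their restrictions to the open subintervals. Let $E$ be the union of the finite orbits that contain an endpoint of $D$, of a domain or of a range. Then $E$ is finite, and the intervals of $D\setminus E$ fall into invariant classes of two kinds. In a *minimal class* every orbit is dense. In a *finite class* all orbits are finite, the isometries map intervals onto intervals, and any two intervals are related by a composition of them.

**(R2)** [Gu, Theorem 5.1 and Lemma 1.18] Let a finitely generated torsion-free group act minimally and nontrivially on a real tree with trivial arc stabilizers. Suppose that it does not split over the trivial group relative to a given finite family of elliptic subgroups. Then the tree is a graph of actions whose nondegenerate vertex actions are surface actions or actions on lines with dense orbits. Distinct vertex trees do not overlap, and an indecomposable subtree lies in one of them.

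**(R3)** [Ho, Theorem 5.3] Let $S=S_0*\dots*S_r*F$ be countable, with $F$ free of finite rank. Let $S$ act minimally and nontrivially on a real tree $Y$ with trivial arc stabilizers, with each $S_i$ elliptic. Then there are cocompact simplicial metric $S$-trees $T_j$ with trivial edge stabilizers, whose nontrivial vertex stabilizers are the conjugates of the $S_i$, with two properties: their translation lengths converge to those of $Y$, and they admit equivariant $1$-Lipschitz maps to $Y$.

**(R4)** [RS, Section 5] Given a surface action of $Q$, a point $y$, a finite set $F\subset Q$ and $\eta>0$, there is $\sigma\in\mathrm{Aut}(Q)$, acting by a conjugation on each boundary subgroup, with $d(y,\sigma(q)y)<\eta$ for all $q\in F$.

**(R5)** [Pe, Lemma 3.11] A non-cyclic finitely generated subgroup of infinite index in a surface group splits freely relative to its intersections with the boundary subgroups. For closed surfaces this holds because the subgroup is free.

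## 3. Lines, surfaces and generic segments

We now build a subgroup of $B$ that has many automorphisms.

### 3.1 Pieces

**Definition 3.1.** A nondegenerate subtree $Y\subseteq X$ is a *piece* if $gY=Y$ whenever $gY$ overlaps $Y$. We write $B_Y$ for its setwise stabilizer, and put $\hat Y=\{g\in B:go\in Y\}$.

For example, $X_H$ is a piece for every convex $H\neq K$.

**Lemma 3.2.** *Let $\mathcal Y$ be a family of pieces, no translate of one overlapping another. For each $Y\in\mathcal Y$, let $\sigma:B_Y\to B$ be a homomorphism and $\theta:\hat Y\to B$ a map such that*
$$\theta(zgk)=\sigma(z)\theta(g)k\qquad(z\in B_Y,\ g\in\hat Y,\ k\in K).$$
*Then $g^{-1}g'\mapsto\theta(g)^{-1}\theta(g')$ extends to a $K$-morphism on $H(\mathcal Y)$. It is short if each induced map $Y\to X$ is $1$-Lipschitz. It is an automorphism of $H(\mathcal Y)$ if each $\sigma$ is an automorphism of $B_Y$ and each $\theta$ is a permutation of $\hat Y$.*

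*Proof.* Let $\Sigma$ consist of the elements $g^{-1}g'$ with $g,g'$ in the same $\hat Y$. If $go=g'o$, the proposed image of $g^{-1}g'$ is itself.

Suppose that $go\ne g'o$ and $kg^{-1}g'=h^{-1}h'k'$ with $k,k'\in K$. Then $z=hkg^{-1}=h'k'g'^{-1}$ maps $[go,g'o]$ onto $[ho,h'o]$. So these arcs come from the same $Y$, and $z\in B_Y$. Hence $\theta(h)k=\sigma(z)\theta(g)$ and $\theta(h')k'=\sigma(z)\theta(g')$. This shows that the map is well defined and satisfies (1), and Lemma 2.4 applies. In the last case, the pairs $(\sigma^{-1},\theta^{-1})$ define the inverse. ∎

### 3.2 Components

A *surface component* is a piece $Y$ whose arcs all have the same stabilizer $N$, and on which $B_Y/N$ has a surface action. Periodic lines are also pieces, and their stabilizers act transitively by translations. We call these two kinds of pieces *components*. Both are indecomposable. Let
$$B_0=H(\{\text{all components}\}).$$

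**Lemma 3.3.**

(a) *A piece which overlaps a component contains it. In particular, overlapping components are equal.*

(b) *If $f$ is an isometric $K$-morphism on $H$, then $f(h)\in B_0$ if and only if $h\in B_0$.*

*Proof.* (a) Let $I$ be an arc common to the piece $Y'$ and the component $Y$. Any arc of $Y$ is covered by a chain of overlapping translates $g_iI$ starting with $I$. Inductively each $g_i$ preserves $Y'$.

(b) By (a), a component overlapping $X_H$ lies in $X_H$. Any element of $B$ taking a point of $X_H$ into $X_H$ lies in $H$. Surface components in $X_H$ are therefore determined by the action of $H$ on $X_H$, and the same holds for $f(H)$.

By Lemma 2.2(b), an arc is periodic exactly when it is fixed by an element loxodromic on $T^*$. An element fixing an arc of $X_H$ has the form $hkh^{-1}$ with $h\in H$ and $k\in K$. Its image is again a conjugate of $k$, so $f$ and $f^{-1}$ preserve periodicity. ∎

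By (a), a surface component $Y$ contains no periodic arc. After a translation we thus have $o\in Y$ and $B_Y=P_W^*\times Q$, where $W$ is closed and $Q\le A_W^*$ is a surface group.

**Lemma 3.4.** *Let $W$ be closed, and let $Q\le A_W^*\cap B$ have a surface action on $Y\subseteq X$. If every arc of $Y$ has stabilizer $P_W^*$ in $B$, then $Y$ is a surface component.*

*Proof.* If $gY$ overlaps $Y$, then $g$ normalizes $P_W^*$. Hence $g\in aP_W^*$ for some $a\in A_W^*$ with $aY=gY$. Let $Q'$ be generated by $Q$ and finitely many such elements $a$. It acts minimally on $Y'=Q'Y$ with trivial arc stabilizers.

We claim that $Q_1=Q$ and $Q_2=aQa^{-1}$ do not generate their free product. Take an arc $I\subseteq Y\cap aY$, and three disjoint subarcs of $I$. Finitely many $Q_i$-translates of each subarc cover $I$. So there is a finite set $E_i\subset Q_i\setminus\{1\}$ such that every $x\in I$ is mapped into $I$ by at least two elements of $E_i$.

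Starting from $x$, we get at least $2^m$ alternating words of length $m$ that keep $x$ in $I$ at each step. Identify $I$ with a real interval. Each letter acts by one of finitely many maps $x\mapsto\pm x+c$, so the number of possible images of $x$ is polynomial in $m$. If the product were free, every $x\in I$ would therefore have nontrivial stabilizer in $Q'$. This is impossible, because $Q'$ is countable and a nontrivial element fixes at most one point.

Now let $Q'$ act on a simplicial tree with trivial edge stabilizers, with the boundary subgroups of $Q$ elliptic. Then $Q$ fixes a unique vertex. By the claim, $aQa^{-1}$ fixes the same vertex, and hence so does $a$. Thus $Q'$ has no such splitting, and (R2) applies.

The subtree $Y$ lies in one vertex tree, which is preserved by $Q$ and by each $a$. So $Q'$ has a surface action on $Y'$. The boundary subgroups of $Q$ are elliptic, hence lie in boundary subgroups of $Q'$. By (R5), $Q$ has finite index in $Q'$. Consequently $Y'=Y$, and the index is at most $|\chi(Q)|$.

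Choose $Q'$ with the largest possible index. It contains all the elements $a$, so $Y$ is a piece with $B_Y=P_W^*\times Q'$. ∎

### 3.3 Generic segments

**Definition 3.5.** Let $W$ be admissible. A *generic segment of type $W$* is an arc $Y=[o,wo]$, with $w\in A_W^*\cap B$, such that $gY$ overlaps $Y$ only if $g\in P_W^*$.

A *stock* for a convex subgroup $H$ is a countable family $\mathcal S$ of generic segments with two properties. It has infinitely many members of each admissible type and each positive integer length. No translate of a member overlaps another member or $X_H$.

A generic segment is a piece, fixed pointwise by $B_Y=P_W^*$. By Lemma 3.3(a), it overlaps no component. For each $p\in Y$ we choose $w_p\in A_W^*$ with $w_po=p$, taking $w_o=1$ and $w_{wo}=w$. These elements centralize $P_W^*$.

**Lemma 3.6.** *Every small convex subgroup has a stock.*

*Proof.* By induction, it suffices to find one segment of a given type $W$ and length $N$, no translate of which overlaps a member of a given small family of arcs.

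For $x\in W\setminus v$, choose a shortest path $v,x_1,\dots,x_r=x$ in the complement graph of $W$. Let $z$ be the product, over all $x$, of the words $x_1\cdots x_r\cdots x_1$. Then $z$ has support $W\setminus v$, and no reduced word for $z$ begins or ends with a letter of $\mathrm{lk}(v)$. It follows that
$$A_{\mathrm{lk}(v)}\cap zA_{\mathrm{lk}(v)}z^{-1}=P_W.$$
Indeed, if $az=zb$ with $a,b\in A_{\mathrm{lk}(v)}$, both sides are reduced. The first letter of $a$ must then come from $b$ and be adjacent to every letter of $z$. Cancel it and repeat.

Label a pair of consecutive edges $0$ if it is a translate of $\{e_0,ve_0\}$, and $1$ otherwise. For an internal binary sequence $(\epsilon_i)$, put
$$w=vz^{\epsilon_1}v\cdots z^{\epsilon_{N\lambda-1}}v.$$
The path $[o,wo]$ has $N\lambda$ edges and label sequence $(\epsilon_i)$. Each of its pairs with label $1$ has stabilizer $P_W^*$.

Let $m=\lfloor\sqrt\lambda\rfloor$, and call a string of $m$ consecutive labels a *window*. We require that no window of $(\epsilon_i)$ equal another window, or the reverse of any window. We also require that none occur, in either direction, along the internal paths chosen to trace the given arcs. For finitely many paths, a random sequence fails with probability $O(\lambda^22^{-m/3})$. By saturation, some sequence works for all of them.

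The trace $Y$ of $[o,wo]$ then has no translate overlapping a given arc. If $gY$ overlaps $Y$, then $g$ fixes the subpath carrying some window. That window is not constant, so $g\in P_W^*$. ∎

### 3.4 Shortening

For a stock $\mathcal S$ for $K$, put $B_{\mathcal S}=\langle B_0,H(\mathcal S)\rangle$.

**Proposition 3.7.** *For every $y\in B_{\mathcal S}$ there is an automorphism $\alpha$ of $B_{\mathcal S}$, fixing $K$ pointwise, with $|\alpha(y)|<1$.*

*Proof.* Let $\mathcal Y$ consist of $\mathcal S$ and one component through $o$ from each orbit. Then $y$ is a product of elements of $K$ and finitely many elements $g^{-1}g'$ with $g,g'\in\hat Y$ and $Y\in\mathcal Y$. Given $Y$, a finite set $F\subset\hat Y$ and $\eta>0$, it suffices to find a bijective pair $(\sigma,\theta)$ as in Lemma 3.2 with $|\theta(g)|<\eta$ on $F$.

*Generic segments.* Take $\sigma=\mathrm{id}$ and $\theta(w_pk)=w_{\rho(p)}k$, where $\rho$ is a permutation of the set $Y$ moving $Fo$ close to $o$.

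*Periodic lines.* We may assume that the axis passes through the vertex $o$. Then $B_Y=P\times A$, where $P\le K$ and $A=\{c^j:j\tau(c)=O(\lambda)\}$. The elements $c^j\in A$ with $j$ divisible by every standard positive integer form a rational vector space $D$.

Since $\lambda/\tau(c)$ is infinite, there is an infinite $M$ with $M!\,\tau(c)=o(\lambda)$. Hence $A=D\,(A\cap K)$. Choose a vector space complement $V$ to $D\cap K$ in $D$, so that $B_Y=(B_Y\cap K)\times V$. Let $\sigma$ fix the first factor and multiply $V$ by a small positive rational. Put $\theta(zk)=\sigma(z)k$.

*Surface components.* Write $B_Y=P_W^*\times Q$. Choose representatives $p$ for the $Q$-orbits in $Y$, and elements $g_p$ with $g_po=p$. Let $\sigma$ be the identity on $P_W^*$, and be given by (R4) on $Q$. Choose $c_p\in Q$ such that $\sigma$ acts on the stabilizer $Q_p$ as conjugation by $c_p$. Then
$$\theta(zg_pk)=\sigma(z)c_pg_pk$$
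is a well-defined permutation of $\hat Y$.

Write an element of $F$ as $g=qg_pk$ with $q\in Q$. If $Q_p=\langle b\rangle\ne1$, then $\theta(g)o$ is the unique point fixed by $\sigma(qbq^{-1})$. It is close to $o$ if we ask in (R4) that this element move $o$ little. If $Q_p=1$, ask that $\sigma(q)$ move $o$ little, and use density of orbits to choose $c_p$ with $c_pp$ close to $o$. ∎

## 4. Approximating solutions of equations

Outside the components, a solution of a finite system can be replaced by one made of generic segments, at an arbitrarily small cost in length.

**Proposition 4.1.** *Let $H\le H_1$ be convex subgroups with $H_1\cap B_0\le H$. Let $\mathcal S$ be a stock for $H$, and put $\tilde H=\langle H,H(\mathcal S)\rangle$. Let $(y_a)$ be a solution in $H_1$ of a finite system of equations with coefficients in $H$, and let $\eta>0$.*

*Then there are a solution $(\tilde y_a)$ in $\tilde H$ and a short $K$-morphism $\pi:\tilde H\to B$ such that*
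$$\pi|_H=\mathrm{id},\qquad\pi(\tilde y_a)=y_a,\qquad|\tilde y_a|\le|y_a|+\eta.$$

*Proof.* **Step 1: Split the system into classes.** By adding variables, assume that each equation has the form $y_a=h$ with $h\in H$, or $y_b=y_a^{-1}$, or $y_c=y_ay_b$. Adding an element of $H_1$ that takes $o$ to the centre of each tripod, we may also assume that $|y_c|=|y_a|+|y_b|$ in the last case. Variables with values in $K$ are kept as constants.

Let $D$ be the disjoint union of the arcs $I_a=[o,y_ao]$. An equation $y_c=y_ay_b$ gives isometries from $I_a$ and $I_b$ into $I_c$. An equation $y_b=y_a^{-1}$ gives an isometry from $I_b$ onto $I_a$. All of these are restrictions of elements of $B$.

Apply (R1), and cut $D$ along $E$ into closed intervals $J$. For each cut point, choose an element of $H_1$ taking $o$ to it, using $1$ and $y_a$ at the ends of $I_a$. This writes each $y_a$ as a product of elements $y_J\in H_1$, with lengths adding.

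The product and inverse equations are then consequences of equations of the forms
$$y_J=k\,y_{J'}^{\pm1}k',\qquad y_J=k\,y_{J'}y_{J''}k'\qquad(k,k'\in K),$$
in which lengths add. The second form occurs when the junction of $I_a$ and $I_b$ is not in $E$, hence only in minimal classes. Each equation involves a single class. We can therefore treat the classes separately, provided we keep every $y_J$ that lies in $H$.

A minimal class has the following property.

**(M)** Given an arc $I$ in the class, every point of every interval $J$ of the class has a neighbourhood in $J$ which is a $B$-translate of a subarc of $I$.

At interior points this is density of orbits. The germ at an endpoint is equivalent to a germ at an interior point, since otherwise nearby points would have finite orbits.

If some $y_J$ lies in $H$, then so do all those of its class. This is clear for finite classes and follows from (M) for minimal ones. We leave such classes unchanged.

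In each remaining class we will select elements $u_e\in A_W^*\cap B$ and numbers $l_e\ge|u_e|$, with $l_e>0$. Each $u_e$ is assigned its own segment of type $W$ in $\mathcal S$, of length at least $l_e$. We write $w_e$ for the element $w_p$ attached to the point of this segment at distance $l_e$ from $o$.

**Step 2: Finite classes.** The equations express all the $y_J$ in terms of one element $u\notin H$. The arc $[o,uo]$ is not periodic, because $H_1\cap B_0\le H$. Multiplying $u$ on both sides by elements of $K$, we may assume that $u\in A_W^*$ and that this arc has stabilizer $P_W^*$.

The remaining equations read $u=ku^{\pm1}k'$. The sign is positive by Lemma 2.2(a). Hence $k\in P_W^*$ and $k'=k^{-1}$, and every element of $A_W^*$ is a solution. Put $u_e=u$ and $l_e=|u|$, and replace $u$ by $w_e$.

**Step 3: Minimal classes.** By (M), the class contains no $H$-arc, and hence no arc of a component. Choose an arc $I$ in the class whose parabolic stabilizer has the largest possible rank. All subarcs of $I$ have the same stabilizer. By (M) and connectedness, all subarcs of any one $J$ have the same stabilizer, and it is conjugate to that of $I$.

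By Lemma 2.2(b), there is a single closed admissible $W$ with the following property. Each $y_J$ can be replaced by some $u_J\in Ky_JK\cap A_W^*$ such that every subarc of $[o,u_Jo]$ has stabilizer $P_W^*$. The equations become
$$u_J=k\,u_{J'}^{\pm1}k'\qquad\text{or}\qquad u_J=k\,u_{J'}k''u_{J''}k'.$$
Since lengths add, the coefficients normalize $P_W^*$, so they lie in $P_W^*\times A_W^*$. Their first coordinates cancel. For solutions in $A_W^*$, we may thus assume that the coefficients lie in $K\cap A_W^*$.

Let $K_0$ be generated by these coefficients and a vertex $v'\in W\setminus v$. Let $S\le A_W^*$ be generated by $K_0$ and the $u_J$. It acts with trivial arc stabilizers on the tree $X_S=\bigcup_JS[o,u_Jo]$. Since $v'$ fixes only $o$, the action is nontrivial and minimal.

Take a Grushko decomposition $S=S_0*\dots*S_r*F$ relative to $K_0$, with $K_0\le S_0$. Each $S_i$ is elliptic. Otherwise (R2) gives a surface action, or a line with dense orbits, inside $X_S$. By Lemma 3.4 in the first case and Lemma 2.2 in the second, the class would contain an arc of a component.

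Apply (R3), and let $\tilde o\in T_j$ be the vertex fixed by $S_0$. The map $\phi:T_j\to X_S$ sends $\tilde o$ to $o$. In both trees, the distance from the base point to its image under $u$ is half the translation length of $v'uv'u^{-1}$. We may therefore fix $j$ so that each $d(\tilde o,u_J\tilde o)$ is as close to $|u_J|$ as we wish.

Choose representatives $x_i$ for the vertex orbits of $T_j$, including $\tilde o$. Choose $\gamma_i\in A_W^*$ with $\gamma_io=\phi(x_i)$, taking $\gamma_i=1$ for $\tilde o$. For a representative $e=[x_i,sx_{i'}]$ of each edge orbit, put $u_e=\gamma_i^{-1}s\gamma_{i'}$, and let $l_e$ be the length of $e$. Then $|u_e|\le l_e$.

Following the edge path from $\tilde o$ to $s\tilde o$ expresses any $s\in S$ as a word in the $u_e^{\pm1}$ and the groups $\gamma_i^{-1}\mathrm{Stab}(x_i)\gamma_i\le K\cap A_W^*$. The edge groups are trivial. Substituting $w_e$ for $u_e$ therefore defines a homomorphism $\iota:S\to A_W^*\cap\tilde H$, equal to the identity on $K_0$, with $|\iota(s)|\le d(\tilde o,s\tilde o)$. Replace each $u_J$ by $\iota(u_J)$.

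**Step 4: Define $\pi$.** Apply Lemma 3.2 to the members of $\mathcal S$, together with $X_H$ if $H\neq K$. Let every $\sigma$ be the inclusion, and take $\theta=\mathrm{id}$ on $H$. On an unused segment, put $\theta(w_pk)=k$.

On the segment assigned to $u_e$, map the initial part of length $l_e$ linearly onto $[o,u_eo]$, and the rest to $u_eo$. Lift this map to elements $\theta(w_p)\in A_W^*$, with $\theta(1)=1$ and $\theta(w_e)=u_e$. These elements centralize $P_W^*$, so the lemma applies.

The resulting $\pi$ is short, fixes $H$, and sends $w_e$ to $u_e$. It therefore sends the new solution to the old one. The length bound follows from Steps 2 and 3. ∎

## 5. Elementary submodels

### 5.1 Extending partial isometries

**Definition 5.1.** A *partial isometry* is an isometric $K$-morphism $f$, defined on a small convex subgroup $H$, which is the identity on $H\cap B_0$.

By Lemma 3.3(b), $f(H)\cap B_0=H\cap B_0$. So the inverse of a partial isometry is a partial isometry.

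Fix such an $f$, and a small convex subgroup $H_1\ge H$ with $H_1\cap B_0\le H$. Choose a subgroup $\Sigma\le H_1$ of cardinality at most $2^{\aleph_0}$ such that $\Sigma o$ is a subtree, $H_1=\langle K,\Sigma\rangle$ and $H=\langle K,\Sigma\cap H\rangle$. It can be chosen to contain any given element of $H_1$.

For $s\in\Sigma\setminus H$, the arc $[o,so]$ is not periodic. Given also $s'\in\Sigma$, we claim that there is $\delta=\delta(s,s')$, with $0<\delta<|s|/10$, such that
$$ks=s'k'\quad\text{and}\quad|k|,|k'|\le\delta\quad\Longrightarrow\quad k,k'\in K.\tag{2}$$
Indeed, if $(k_1,k_1')$ and $(k_2,k_2')$ are sufficiently short solutions, then $k_1^{-1}k_2$ fixes $[o,so]$ by Lemma 2.2(c). Hence $|k_1|=|k_2|$ and $|k_1'|=|k_2'|$. If one of these two values is positive, take $\delta$ smaller than it.

Let $\Phi$ be the following small family of internal conditions on variables $(x_s)_{s\in\Sigma}$.

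1. $x_sx_{s'}=x_{ss'}$ for all $s,s'$, and $x_s=f(s)$ for $s\in\Sigma\cap H$.
2. $|\ell(x_s)-\ell(s)|\le\lambda/j$ for all $s$ and all standard $j\ge1$.
3. For $s\in\Sigma\setminus H$ and $s'\in\Sigma$: all $k,k'\in G^*$ with $\ell(k),\ell(k')\le\delta(s,s')\lambda$ satisfy
$$ks=s'k'\iff kx_s=x_{s'}k'.$$

By Lemma 2.4, every solution of $\Phi$ defines a partial isometry on $H_1$ extending $f$.

**Proposition 5.2.** *Let $\mathcal S$ be a stock for $\langle H,f(H)\rangle$. Every finite subset of $\Phi$ has a solution in $\langle f(H),H(\mathcal S)\rangle$.*

*Proof.* We form a finite system over $H$ which the elements $s$ themselves solve. Include the relevant equations of item 1, with $s$ in place of $f(s)$. For each relevant pair $(s,s')$ in item 3, add the following equations.

- Add $k_0x_s=x_{s'}k_0'$ for one solution $(k_0,k_0')\in K^2$ of $k_0s=s'k_0'$, if there is one.
- Add $px_s=x_s(s^{-1}ps)$ for finitely many $p$ that internally generate the parabolic stabilizer of $[o,so]$.

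By transfer, the last equations imply the same equation for every $p$ in that stabilizer. Any solution $(k,k')\in K^2$ of $ks=s'k'$ has the form $(k_0p,\,k_0's^{-1}ps)$ for such a $p$. Hence the added equations imply $kx_s=x_{s'}k'$ for all these solutions.

Proposition 4.1 gives elements $\tilde s\in\tilde H$ and a short map $\pi$, with $|s|\le|\tilde s|\le|s|+\eta$. Choose $\eta$ smaller than the relevant numbers $1/j$ and $\delta(s,s')$. By Corollary 2.5, $f$ and the identity on $H(\mathcal S)$ extend to an isometric $K$-morphism $\tilde f$ on $\tilde H$. Put $x_s=\tilde f(\tilde s)$. Items 1 and 2 hold, and so does the forward implication of item 3, by (2).

Conversely, suppose that $kx_s=x_{s'}k'$ with $|k|,|k'|\le\delta$. Then $k[o,x_so]$ overlaps $[o,x_{s'}o]$. As $\tilde f(\tilde H)$ is convex, it contains $k$, and therefore also $k'$. Write $k=\tilde f(\kappa)$ and $k'=\tilde f(\kappa')$, so that $\kappa\tilde s=\tilde s'\kappa'$.

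Applying $\pi$ gives $\pi(\kappa)s=s'\pi(\kappa')$, with $|\pi(\kappa)|,|\pi(\kappa')|\le\delta$. By (2), both elements lie in $K$. The added equations then give $\pi(\kappa)\tilde s=\tilde s'\pi(\kappa')$. Consequently
$$u=\pi(\kappa)^{-1}\kappa$$
lies in $\ker\pi$ and moves both endpoints of $J=[o,\tilde so]$ by at most $\delta$. It thus translates the middle part of $J$ by some amount $d\in[0,\delta]$.

If $d>0$, a power of $u$ carries a point of $J$ to another point of $J$ at distance more than $|s|/2$. The map of trees induced by $\pi$ identifies these two points. But this map is $1$-Lipschitz and brings the endpoints of $J$ closer by at most $\eta$, a contradiction.

So $d=0$, and $u$ is conjugate in $\tilde H$ to an element of $K$. Since $\pi$ is injective on $K$, we get $u=1$. Thus $k=\kappa=\pi(\kappa)$, and it follows that $k'=\kappa'=\pi(\kappa')$. Hence $ks=s'k'$. ∎

**Corollary 5.3.** *Partial isometries preserve the truth in $B$ of all first-order formulas.*

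*Proof.* Partial isometries are closed under inverses. By back-and-forth, it suffices to extend a given one, $f:H\to B$, to a given $y\in B$.

Take a small convex $H_1$ containing $H$ and $y$. The convex subgroup $H_0=H_1\cap B_0$ is small. Indeed, an arc overlaps only countably many components, and each component is covered by translates of any one of its arcs. By Corollary 2.5, $f$ and $\mathrm{id}_{H_0}$ extend to a partial isometry on $\langle H,H_0\rangle$.

We may therefore assume that $H_1\cap B_0\le H$. By Lemma 3.6, Proposition 5.2 and saturation, $\Phi$ has a solution. ∎

### 5.2 The embedding theorem

**Theorem 5.4.** *For every infinite $\lambda$ and every stock $\mathcal S$ for $K$, the groups $B_\lambda$ and $B_{\mathcal S}$ are elementary subgroups of $G^*$.*

*Proof.* We show by induction on formulas, for all $\lambda$ and $\mathcal S$ simultaneously, that truth in these subgroups agrees with truth in $G^*$. Only the existential step needs an argument. Assume the assertion for $\psi(\bar x,y)$, and call $y$ a *witness* for $\bar a$ if $G^*\models\psi(\bar a,y)$.

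**Step 1: If $\bar a\in B_{\mathcal S}$ has a witness $y\in B$, it has one in $B_{\mathcal S}$.** There is a finite $\mathcal S_0\subset\mathcal S$ with $\bar a\in\langle B_0,H(\mathcal S_0)\rangle$. Take a small convex $H_1$ containing $\bar a$, $y$ and $H(\mathcal S_0)$, and put
$$H=\langle H_1\cap B_0,H(\mathcal S_0)\rangle.$$
Then $\bar a\in H\le B_{\mathcal S}$, and $\mathcal S\setminus\mathcal S_0$ is a stock for $H$. Form $\Phi$ for $f=\mathrm{id}_H$, with $y\in\Sigma$.

By Corollary 5.3 and the induction hypothesis, $x_y$ is a witness in every solution of $\Phi$. Being a witness is an internal condition. By saturation, some finite subset of $\Phi$ already implies it. Proposition 5.2 solves that subset in $B_{\mathcal S}$.

**Step 2: If $\mu$ is infinite and $\bar a\in B_\mu$ has a witness, it has one in $B_\mu$.** The set of witnesses is internal, so we may choose a witness $y$ with $\ell(y)$ minimal. Suppose that $y\notin B_\mu$, and work at the scale $\lambda=\ell(y)$. Then $\lambda/\mu$ is infinite, so $\bar a\in K$.

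Choose a stock $\mathcal S$ at this scale. Step 1 gives a witness $y_1\in B_{\mathcal S}$. By Proposition 3.7, some automorphism $\alpha$ of $B_{\mathcal S}$ fixes $\bar a$ and satisfies $|\alpha(y_1)|<1$. By the induction hypothesis, $\alpha(y_1)$ is a witness. But $\ell(\alpha(y_1))<\lambda$, which contradicts minimality.

The two steps give the assertion for $\exists y\,\psi$. ∎

*Proof of Theorem 1.2.* Let $\mathrm{lk}(t)=W^\perp$ as in Definition 1.1. Choose $v\in W$, and put $G_0=A_{\Gamma\setminus t}$. Take a stock $\mathcal S$ for $K$, and a member $[o,wo]$ of type $W$.

The element $t$ lies in $K$ and centralizes $P_W^*$. Apply Lemma 3.2 with $\theta(wk)=wtk$ for $k\in K$, and with $\theta$ and $\sigma$ the identity everywhere else. This gives an automorphism of $B_{\mathcal S}$ which fixes $K$ and sends $w$ to $wt$. By Theorem 5.4, $w$ and $wt$ have the same type over $G_0$ in $G^*$.

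On the other hand, $w\in A_W^*$ centralizes $\mathrm{lk}(t)$. By transfer, $G^*$ has an automorphism which fixes $G_0$ and sends $t$ to $wt$. Hence $t$ and $w$ have the same type over $G_0$.

Suppose now that $G\models\psi(\bar a,y)$ with $\bar a\in G_0$. Write $y=y(t)$ as a word in $t$ over $G_0$. Then $G^*\models\psi(\bar a,y(w))$, and $y(w)\in G_0^*$. By transfer, some $y'\in G_0$ satisfies $G\models\psi(\bar a,y')$. The Tarski–Vaught test gives $G_0\prec G$. ∎

## 6. Full classification

We now recover the core from the theory. Let $\mathcal W(\Gamma)$ be the graph whose vertices are the closed irreducible subsets of $\Gamma$. Two of them are adjacent, or *orthogonal*, if $W'\subseteq W^\perp$. The singletons are *marked*.

If $U$ is irreducible, so is $U^{\perp\perp}$, because each of its vertices is non-adjacent to some vertex of $U$. In particular, a vertex $x$ has a *class* $[x]=\{x\}^{\perp\perp}\in\mathcal W(\Gamma)$. Let $m(W)$ be the number of vertices of class $W$. Two vertices are adjacent exactly when their classes are orthogonal. Thus $\mathcal W(\Gamma)$ and $m$ determine $\Gamma$.

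**Lemma 6.1.** *If $t$ is redundant, then $W\mapsto W\setminus t$ is an isomorphism of marked graphs $\mathcal W(\Gamma)\to\mathcal W(\Gamma\setminus t)$. Moreover $(W\setminus t)^\perp=W^\perp$.*

*Proof.* Let $\mathrm{lk}(t)=W_0^\perp$ as in Definition 1.1. A closed set contains $t$ if and only if it contains $W_0$. So removing $t$ from a closed set does not change its orthogonal.

A path through $t$ in the complement graph of $W$ can be rerouted through $W_0$. Thus $W\setminus t$ is irreducible, and it is closed in $\Gamma\setminus t$. The inverse map sends $U$ to its closure $U^{\perp\perp}$ in $\Gamma$. Orthogonality is preserved. So is the marking, since $|W_0|\ge2$. ∎

**Lemma 6.2.** *A graph without redundant vertices is determined by the marked graph $\mathcal W(\Gamma)$.*

*Proof.* We must recover $m$. Inclusion is determined, since $W'\subseteq W$ exactly when everything orthogonal to $W$ is orthogonal to $W'$. Let $W^-$ be the union of the members of $\mathcal W(\Gamma)$ properly contained in $W$. Then $W\setminus W^-$ is the set of vertices of class $W$.

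If $W^-=\emptyset$, then $m(W)=1$ when $W$ is marked. Otherwise $m(W)=2$, since among three vertices of class $W$ one would be redundant.

If $W^-\ne\emptyset$, then $m(W)\le1$, since a vertex $t$ of class $W$ would otherwise be made redundant by $W\setminus t$. We claim that
$$m(W)=0\iff W^-\text{ is irreducible and }(W^-)^\perp=W^\perp.$$
The forward implication is clear. If the right side holds, then $W^-$ is not a singleton, as its vertex would have class $W$. So any vertex of class $W$ would be redundant.

Both conditions on the right can be read in $\mathcal W(\Gamma)$. The first says that the members properly contained in $W$ are connected under non-orthogonality. The second says that anything orthogonal to all of them is orthogonal to $W$. ∎

**Proposition 6.3.** *If $A_\Gamma\equiv A_\Delta$, then $\mathcal W(\Gamma)$ and $\mathcal W(\Delta)$ are isomorphic marked graphs.*

*Proof.* We use Servatius' centralizer theorem [Ser]. Up to conjugacy, any element is $g=r_1^{e_1}\cdots r_k^{e_k}$ with $e_i\neq0$. Here the $r_i$ are cyclically reduced, are not proper powers, and have irreducible, pairwise orthogonal supports. If $U$ is the union of these supports, then
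$$C(g)=\langle r_1\rangle\times\dots\times\langle r_k\rangle\times A_{U^\perp}.$$
If $k=1$, call $g$ *irreducible* and put $W(g)=U^{\perp\perp}$.

Call two vertices *twins* if they are adjacent and have the same other neighbours. A vertex $x$ with a twin satisfies $[x]=\{x\}$. Two irreducible elements have the same centralizer exactly when they have a common root or are simultaneously conjugate to powers of twins.

The centre $Z(g)$ of $C(g)$ has a basis $b_1,\dots,b_l$, formed by the $r_i$ and the central vertices of $A_{U^\perp}$. The centralizer of $\prod b_i^{f_i}$ is the intersection of the $C(b_i)$ with $f_i\ne0$. So the elements of $Z(g)$ whose centralizer differs from $C(g)$ generate the span $Z'(g)$ of those $b_i$ with $C(b_i)\ne C(g)$.

Each element of $Z'(g)$ is a product of at most $\max(|\Gamma|,|\Delta|)$ such elements. Hence the same formulas define, in both groups, the number $\nu(g)$ given by
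$$[Z(g):Z'(g)Z(g)^2]=2^{\nu(g)}.$$
We have $\nu(g)\ge1$ exactly when $C(g)$ is the centralizer of an irreducible element. For irreducible $b$ we have $\nu(b)=1$, unless $b$ is conjugate to a power of a vertex with twins. In that case $\nu(b)$ is the size of the twin class.

On elements with $\nu\ge1$, let $R(g,g')$ say that some conjugate of $g'$ commutes with $g$ and has centralizer different from $C(g)$. This relation depends only on the centralizers. An irreducible element of $\langle r\rangle\times A_{U^\perp}$ is a power of $r$ or lies in $A_{U^\perp}$. It follows that, for irreducible $b,b'$, the relation $R(b,b')$ holds exactly when $W(b)$ and $W(b')$ are orthogonal and are not a pair of twin singletons.

Declare $g\approx g'$ if their centralizers are conjugate, or if $\nu(g)=\nu(g')=1$ and $R(g,\cdot)=R(g',\cdot)$. When $\nu(b)=1$, the vertices $x$ with $R(b,x)$ are those of $W(b)^\perp$. The quotient by $\approx$, with adjacency $R$, is therefore $\mathcal W(\Gamma)$ with each twin class merged to a point. Replacing each point by a clique of size $\nu$ recovers $\mathcal W(\Gamma)$.

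Finally, $W$ is marked exactly when the centralizers in its $\approx$-class are all conjugate. Indeed, if $|W|\ge2$, two positive words with support $W$ and non-proportional exponent sums have non-conjugate centralizers.

The same formulas thus interpret in both groups finite labelled graphs which determine $\mathcal W(\Gamma)$ and $\mathcal W(\Delta)$. Elementarily equivalent finite structures are isomorphic, and the result follows. ∎

*Proof of Theorem 1.3.* By Lemmas 6.1 and 6.2, every core of $\Gamma$ is determined up to isomorphism by $\mathcal W(\Gamma)$. This gives uniqueness. By Proposition 6.3, it also shows that elementarily equivalent groups have isomorphic cores. Conversely, by Theorem 1.2, $A_\Gamma$ is elementarily equivalent to the group of its core. ∎

## 7. An obstruction to homogeneity

As in [DP], homogeneity forces every automorphism of a finitely generated elementary subgroup to extend to the whole group.

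*Proof of Theorem 1.4.* Let $\alpha$ be an automorphism of $\Gamma_0$. By Theorem 1.2, the tuple of vertices of $\Gamma_0$ and its image under $\alpha$ have the same type in $A_\Gamma$. So some $\beta\in\mathrm{Aut}(A_\Gamma)$ extends $\alpha$. By Lemma 6.1, $\alpha$ also acts on the marked graph $\mathcal W(\Gamma)$.

Let $W$ be unmarked, and put $U=W\cap\Gamma_0$. Then $U$ is irreducible, $|U|\ge2$ and $U^\perp=W^\perp$. The centralizer of $A_U$ is $A_{W^\perp}$, and its double centralizer is $Z(A_{W^\perp})\times A_W$. Passing to quotients by the centres, $\beta$ induces an isomorphism $A_W\cong A_{\alpha W}$. Hence $|W|=|\alpha W|$, and this also holds for marked $W$.

Since $|W|=\sum_{W'\subseteq W}m(W')$, induction gives $m(\alpha W)=m(W)$ for all $W$. Extend $\alpha$ by any bijections from the deleted vertices of class $W$ to those of class $\alpha W$. Adjacency depends only on classes, so this is an automorphism of $\Gamma$. ∎
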